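\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\C}{\mathbf C}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Fr}{\mathsf F}
\newcommand{\ord}{\operatorname{ord}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{\textbf{Serre's Uniformity Question at One Additive Prime}\\[1mm]
and the Trivial Solutions of $x^2+y^3=z^p$\\[3mm]
\large A proof by Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve without complex multiplication whose
conductor is $2^kM$ with $k\le7$, or $3^kM$ with $k\le4$, where $M$ is
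squarefree. We prove that its mod $p$ representation is surjective for every
prime $p>37$, the bound proposed by Serre. We also prove the Frey--Mazur
conjecture for the Fermat cubic at every prime $p\ge17$, and for
$y^2=x^3-x$ at every prime $p>37$. Finally, for $p>37$ we show that the two
twists of $X(p)$ produced by the trivial solutions of $x^2+y^3=z^p$ carry no
nontrivial solution.

The open case in each statement is the nonsplit Cartan case, where Mazur's
rank-zero method is unavailable. We use quotients of rank one instead.
Kolyvagin's theorem makes a hypothetical point proportional to a Heegner
point. At the prime which ramifies in the CM field, both points lie in one
supersingular residue disc. The proportionality then becomes a polynomial
equation for a Hecke eigenvalue, and the trace formula supplies a newform
which violates it.
\end{abstract}

\begin{quote}\small
\textit{2020 Mathematics Subject Classification.}
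Primary 11G05; Secondary 11D41, 11F80, 11G18.\par
\textit{Keywords.} Serre's uniformity question; Frey--Mazur conjecture;
generalized Fermat equations; Heegner points; Chabauty's method.
\end{quote}

\tableofcontents

\section{Introduction: the frontier and the advance}

\subsection{The problem and the theorems}

A descent on a generalized Fermat equation leaves finitely many twists of a
curve. The hardest twists contain a trivial solution, since no local argument
can show that they are empty. For one signature they can be attacked by
computing a Mordell--Weil group and applying Chabauty's method; a recent
example of this kind of computation is Chocian's treatment of
$x^3+y^5=z^7$ \cite{Ch}. In a family of signatures the genus is unbounded,
and an argument uniform in the exponent is needed. For $x^2+y^3=z^p$ the
required statement is a case of Serre's uniformity question. We prove that
case, and more.

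\begin{theorem}\label{thm:serre}
Let $E/\Q$ be an elliptic curve without complex multiplication. Suppose that
its conductor is $2^kM$ with $k\le7$ and $M$ odd, or $3^kM$ with $k\le4$ and
$3\nmid M$, where $M$ is squarefree. Then
$G_\Q\to\operatorname{Aut}(E[p])$ is surjective for every prime $p>37$.
\end{theorem}

Write
\[
 E_{27}:y^2+y=x^3-7,\qquad E_{32}:y^2=x^3-x,\qquad E_{288}:y^2=x^3+3x .
\]
The first curve is the Fermat cubic. The Frey--Mazur conjecture predicts that,
for $p$ beyond a small bound, the Galois module $E[p]$ determines the isogeny
class of $E$.

\begin{theorem}\label{thm:FM}
Let $E'$ be a quadratic twist of $E_{27}$ and $p\ge17$ a prime, or let $E'$ be
a quadratic twist of $E_{32}$ and $p>37$ a prime. Every elliptic curve $E/\Q$
with $E[p]\simeq E'[p]$ is isogenous to $E'$ over $\Q$.
\end{theorem}

\begin{theorem}\label{thm:fermat}
Let $p>37$ be prime, and let $a,b,c$ be nonzero coprime integers with
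$a^2+b^3=c^p$. The Frey curve $y^2=x^3+3bx-2a$ is not congruent modulo $p$ to
a quadratic twist of $E_{27}$ or of $E_{288}$. Consequently $4\nmid b$ and
$9\nmid a$. The assertions about $E_{27}$ and about $b$ hold for all
$p\ge17$.
\end{theorem}

We do not answer Serre's question for all curves, and we do not solve
$x^2+y^3=z^p$. Section~\ref{sec:end} says where the method stops.

\subsection{Prior work}

Serre asked whether the mod $p$ representation of a non-CM elliptic curve
over $\Q$ is surjective for all $p>37$ \cite{Se72,Se81}. Mazur proved this for
semistable curves \cite{Ma}. In general, by \cite{Ma,Se81,BPR}, a failure of
surjectivity for $p>37$ puts the image in the normalizer of a nonsplit Cartan
subgroup. Darmon and Merel \cite{DM}, and then Lemos \cite{Le}, handled this
case for curves with a rational isogeny. The extra level structure provides a
quotient of rank zero. No such structure is assumed here.

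Studnia studied the Jacobians of the twisted curves $X_E(p)$ \cite{St1}, and
used Mazur's strategy to determine the congruences modulo $23$ to
$y^2=x^3-23$ \cite{St2}. This is the closest earlier result to
Theorem~\ref{thm:FM}. Dogra and Le Fourn used quotients of rank one to show
that quadratic Chabauty applies to $X_{\rm ns}^+(p)$ \cite{DL}. Jaswal
isolated the CM points of $X^+_{\rm ns}(121)$ in their residue discs by
expanding differentials at those points and comparing valuations \cite{Ja}.

Freitas, Naskr\k{e}cki and Stoll reduced $x^2+y^3=z^p$ to twists of $X(p)$
attached to seven elliptic curves \cite{FNS}. Two of them, $E_{27}$ and
$E_{288}$, come from trivial solutions. They removed these two when $p$ splits
in the CM field, and for $p=11$ and $13$.

Two announcements of December 2026 bear on the subject. As reported in
\cite[\S1.3]{Chi}, OpenAI has released a formal proof of Beal's conjecture.
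That conjecture does not cover signatures containing the exponent $2$. As
reported in \cite[\S1.4]{Tu}, Alp\"oge has announced Vojta's conjecture, and
surjectivity over $\Q$ for $p>2^{2^{161}}$. We use neither announcement. The
point of our theorems is that they start at $17$ and $37$.

\subsection{What is added here}

\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=2.2em]
\item We work on the full twist of $X(p)$, with characters of the Cartan
subgroup which are nontrivial on the units of the CM field. This gives a
Chabauty equation involving only integrals within residue discs.
\item At the ramified prime we compute the leading part of this equation. It
does not depend on $p$, and it depends on the newform only through one Hecke
eigenvalue.
\item We prove the necessary nonvanishing for every $p$ in the stated range.
No $L$-value or Mordell--Weil group has to be computed.
\end{enumerate}

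\subsection{A map of the proof}

\begin{center}\small
\begin{tabular}{@{}lll@{}}
\toprule
stage & status & place\\ \midrule
Borel, exceptional and split Cartan images & imported \cite{Ma,Se81,BPR} & \S\ref{sec:main}\\
the seven curves for $x^2+y^3=z^p$ & imported \cite{FNS} & \S\ref{sec:main}\\
position of the hypothetical point & standard methods & \S\ref{sec:disc}\\
choice of newform and differential & new & \S\ref{sec:form}\\
rank one from a nonzero Heegner point & imported \cite{Ko,Ne} & \S\ref{sec:rank}\\
the equations at $3$ and at $2$ & new & \S\S\ref{sec:three}--\ref{sec:two}\\
\bottomrule
\end{tabular}
\end{center}

\section{The twisted curve and its supersingular disc}\label{sec:disc}

\paragraph{Provenance.}
This section uses the moduli interpretation of modular curves \cite{KM} and
the Eichler--Shimura congruence.

\medskip
We treat three cases together. In each, $p$ is inert in $K$, the prime $\ell$
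is ramified in $K$, and $E_1$ is a curve over $\Q$ which is $\ell$-isogenous
to $E_0$.
\[
\begin{array}{c|cccccl}
\text{case}&\ell&K&E_0&j(E_1)&E_*&\\ \hline
\mathrm A&3&\Q(\sqrt{-3})&E_{27}&-12288000&E_{27}&p\equiv2\ (3),\ p\ge17\\
\mathrm B&2&\Q(i)&E_{32}&66^3&E_{32}&p\equiv3\ (4),\ p>37\\
\mathrm C&2&\Q(i)&E_{32}&66^3&E_{288}&p\equiv3\ (4),\ p>37
\end{array}
\]

\begin{proposition}\label{prop:main}
Let $E/\Q$ have no complex multiplication, and suppose that $E$ is congruent
modulo $p$ to a quadratic twist of $E_*$. Then we are in case~C, and
$\ord_2j(E)=3$.
\end{proposition}

The proof occupies Sections~\ref{sec:disc}--\ref{sec:two}. Fix such a curve
$E$ and an embedding $\Qb\subset\C_\ell$. Let $\OO$ be the valuation ring of
$\C_\ell$, with maximal ideal $\m$ and with $\ord\ell=1$. Let $W\subset\OO$ be
the ring of Witt vectors of $\overline\F_\ell$, and let $I$ be the inertia
group at $\ell$. A bar denotes reduction modulo $\m$.

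\subsection{Two points in one disc}

Put $V=E_0[p]$ and $G=\operatorname{PGL}(V)$. The Cartan subgroup
$C=(\OO_K/p)^\times/\F_p^\times$ is cyclic of order $p+1$, and its normalizer
$\mathcal N$ is dihedral. The projective representation
$\rho_0:G_\Q\to\mathcal N$ of $E_0$ satisfies $\rho_0^{-1}(C)=G_K$. Let
$\zeta\in C$ be the image of a generator of $\OO_K^\times$; it has order
$\ell$. Let $\theta\in C$ be the image of $\sqrt{-3}$ or of $1+i$. Then
$\theta^2=1$ if $\ell=3$, and $\theta^2=\zeta$ if $\ell=2$.

Let $Y$ be the compactified coarse moduli curve of pairs $(A,\varphi)$, where
$\varphi:A[p]\to V$ is an isomorphism taken up to scalars. Here the Galois
action on $V$ is ignored. The curve $Y$ is smooth over $\Z[1/p]$ and has two
geometric components, each isomorphic to $X(p)$. The group $G$ acts on
$\varphi$, commuting with Galois and with the Hecke correspondences. If $A$ is
defined over $\Q$ and $\varphi$ carries its projective representation to
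$\rho$, then
\begin{equation}\label{eq:law}
 \sigma(A,\varphi)=\rho(\sigma)^{-1}(A,\varphi)\qquad(\sigma\in G_\Q).
\end{equation}

Let $\bar x$ be the reduction of $(E_0,\mathrm{id})$. It lies over the unique
supersingular curve $\bar E$ in characteristic $\ell$. Its stabilizer in $G$ is
$\widetilde\Gamma=\operatorname{Aut}(\bar E)/\pm1$, which is $S_3$ for
$\ell=3$ and $A_4$ for $\ell=2$. Let $\Gamma$ be the unique subgroup of
$\widetilde\Gamma$ of order $2\ell$. We have
$C\cap\widetilde\Gamma=\langle\zeta\rangle$.

We claim that $\rho_0(I)=\Gamma$. By \eqref{eq:law}, $\rho_0(I)$ fixes
$\bar x$, and it is not contained in $C$. If it did not contain $\zeta$, it
would have order two. Inertia would then act on $E_0[p]$ by a sum of two
inverse characters, and the conductor exponent would be even. The exponent is
$3$ or $5$, which proves the claim.

Let $\eta=(-1)^e$ be the quadratic character of $\Q(\sqrt{-3})$. The curve
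$E_{288}$ is the quartic twist of $E_{32}$ by $-3$, so its projective
representation is $\rho_0\zeta^e$. Note that $\eta$ is unramified at $2$.

\begin{lemma}\label{lem:position}
There are points $P,Q\in Y(\Qb)$ above $j(E)$ and $j(E_1)$, both reducing to
$\bar x$, which satisfy \eqref{eq:law} for homomorphisms
$\rho_P,\rho_Q:G_\Q\to\mathcal N$. These map $I$ onto $\Gamma$ and agree with
$\rho_0$ modulo $\langle\zeta\rangle$. On $G_K$ we have $\rho_P=\rho_Q$ in
cases A and B, and $\rho_P=\rho_Q\zeta^e$ in case C. In case B, either
$\rho_P=\rho_Q$, or $\rho_P=\zeta\rho_Q$ outside $G_K$.
\end{lemma}

\begin{proof}
The congruence gives a point $P$ satisfying \eqref{eq:law} for $\rho_0$, or
for $\rho_0\zeta^e$ in case C. Its reduction is fixed by $\Gamma$. Ordinary
points have trivial stabilizer and cusps have stabilizer of order $p$. Hence
the reduction is $g\bar x$ for some $g\in G$, and $g$ normalizes $\Gamma$.

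The normalizer of $\Gamma$ is $\widetilde\Gamma\cup\theta\widetilde\Gamma$.
Indeed, for $\ell=3$ every automorphism of $\Gamma$ is inner and its
centralizer is $\langle\theta\rangle$. For $\ell=2$ the group $\Gamma$ is its
own centralizer, so the normalizer has order at most $24$. Thus $P$ or
$\theta^{-1}P$ reduces to $\bar x$. Passing to $\theta^{-1}P$ conjugates the
homomorphism by $\theta$. This leaves it unchanged on $G_K$ and multiplies it
by $\theta^2$ elsewhere. The isogeny $E_1\to E_0$ gives $Q$ in the same way.
\end{proof}

\subsection{A coordinate and the action of Frobenius}

The formal neighbourhood of $\bar x$ is the deformation space of $\bar E$. We
parametrize it by a map $\iota:\operatorname{Spf}W[[\tau]]\to Y$, using a
family defined over $\Z_\ell$.

For $\ell=3$ take the Legendre family with parameter $(\tau+1)/(\tau-1)$.
Then $\widetilde\Gamma$ acts through the group generated by $\tau\mapsto-\tau$
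and $\tau\mapsto(\tau-3)/(\tau+1)$, and
\[
 j=64(\tau^2+3)^3/(\tau^2-1)^2 .
\]
For $\ell=2$ take the Hesse family $x^3+y^3+z^3=3\tau xyz$. Then
\[
 j=27\tau^3(\tau^3+8)^3/(\tau^3-1)^3,
\]
and the involutions in $\Gamma$ act by
\[
 i_b(\tau)=\frac{b\tau+2b^2}{\tau-b}\qquad(b^3=1).
\]
They are conjugate in $\widetilde\Gamma$, so we may arrange that $\zeta$ acts
as $i_1$. Write $P=\iota(\tau_P)$ and $Q=\iota(\tau_Q)$.

For a differential $g$ on $Y_\OO$, write
$\iota^*g=\sum_{k\ge1}a_k(g)\tau^{k-1}d\tau$. The formulas above show that
\begin{equation}\label{eq:tangent}
 a_1(\zeta^*g)\equiv a_1(g),\qquad a_1(s^*g)\equiv\pm a_1(g)
 \pmod\ell\qquad(s\in\Gamma).
\end{equation}
Let $\Fr\in G$ be induced by the Frobenius endomorphism of the fibre at
$\tau=0$. That endomorphism has square $-\ell$, so $\Fr^2=1$.

\begin{lemma}\label{lem:frob}
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item We have $\Fr\in\theta\Gamma$, and $\Fr$ commutes with $\zeta$.
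\item Let $\sigma$ be an element of the Weil group of $\Q_\ell$ inducing the
$k$th power of Frobenius. Then $\sigma\tau_P=s_P(\sigma)\tau_P$, where
$s_P(\sigma)=\Fr^k\rho_P(\sigma)^{-1}$ lies in $\Gamma$. The same holds for
$Q$, and $s_P(\sigma)\equiv s_Q(\sigma)$ modulo $\langle\zeta\rangle$.
\item For every $k$, we have $a_{\ell k}(g)\equiv a_k(\Fr^*T_\ell g)\pmod\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Our family is defined over $\Z_\ell$. Therefore
$\sigma\iota(\tau)=\Fr^{-k}\iota(\sigma\tau)$, and the Frobenius map of the
special fibre sends $\iota(\tau)$ to $\Fr^{-1}\iota(\tau^\ell)$.

The transformation by which $\zeta$ acts has rational coefficients, so $\Fr$
commutes with $\zeta$. Both $\Fr$ and $\theta$ come from purely inseparable
endomorphisms of degree $\ell$, so $\Fr\in\theta\widetilde\Gamma$. For
$\ell=2$ the centralizer of $\zeta$ in $\widetilde\Gamma$ is $\Gamma$. This
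proves (a).

Formula \eqref{eq:law} gives $\iota(\sigma\tau_P)=s_P(\sigma)\iota(\tau_P)$,
so $s_P(\sigma)\in\widetilde\Gamma$. For $\ell=2$ this element centralizes
$\zeta$. This proves (b).

The diamond operators are trivial on $Y$. By Eichler--Shimura, $T_\ell$ acts
on differentials modulo $\ell$ as the trace along Frobenius, that is, as the
Cartier operator. This proves (c).
\end{proof}

\section{The choice of a differential}\label{sec:form}

\paragraph{Provenance.}
The input is the Eichler--Selberg trace formula with character \cite{SV}. The
two lemmas are new.

\subsection{A newform with prescribed reduction}

Let $\psi$ be a character modulo $p$ with $\psi^2\ne1$. Its values lie in $W$,
by the congruence imposed on $p$. Let $f\in S_2(\Gamma_0(p),\psi^2)$ be a
newform, and let $\lambda_n$ be its $n$th coefficient divided by $\psi(n)$. We
call $f$ \emph{admissible} if its coefficients generate an extension of
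$W[1/\ell]$ of degree prime to $\ell$.

\begin{lemma}\label{lem:newform}
In case A there is an admissible $f$ with $\bar\lambda_3\notin\F_3$. In cases
B and C, for every monic cubic $B\in\F_2[X]$, there is an admissible $f$ with
$\bar\lambda_3B(\bar\lambda_2)\ne0$.
\end{lemma}

\begin{proof}
Fix $\psi$. Newforms conjugate over $W[1/\ell]$ have the same reduction. In a
sum over all $f$, taken modulo $\m$, the inadmissible forms therefore
contribute nothing. For $n\in\{3,6,12,24\}$ the trace formula reads
\begin{equation}\label{eq:trace}
 -\sum_f\lambda_n=
 \sum_{\substack{d\mid n\\ d^2<n}}d\bigl(\psi(n/d^2)+\psi(d^2/n)\bigr)
 +\frac12\sum_{t^2<4n}\mathbf H(4n-t^2)
   \sum_{\substack{x\in\F_p\\x^2-tx+n=0}}\psi(x^2/n),
\end{equation}
where $\mathbf H$ is the Hurwitz class number.

In case A take $n=3$. The terms $t=0,\pm3$ are empty, since $-3$ is not a
square modulo $p$. Also $\mathbf H(8)=\mathbf H(11)=1$. The right side is
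therefore $\sum_{y\in S}\psi(y)$, where
\[
 S=\{y\in\F_p^\times:\ y+y^{-1}\in\{10/3,\,-5/3,\,-2/3\}\}.
\]
This set contains $3$ and has at most six elements.

Suppose the lemma fails. Then $\sum_{y\in S}\psi(y)$ reduces into $\F_3$ for
every $\psi$; this is automatic when $\psi^2=1$. The sum is thus congruent to
its cube $\sum_{y\in S}\psi(y^3)$. Since $3\nmid p-1$, Fourier inversion shows
that $S$ is stable under cubing. In particular $27\in S$, so $p$ divides
$640$, $775$ or $748$. Given $p\equiv2\pmod3$ and $p\ge17$, this forces
$p=17$. But then $S$ contains $3,10,14,7$ and their four inverses, which is
too many.

For cases B and C, Appendix~\ref{app:trace} deduces from \eqref{eq:trace}
that $\sum_f\bar\lambda_3B(\bar\lambda_2)\ne0$ for some $\psi$.
\end{proof}

\subsection{A first coefficient which is almost a unit}

Fix an admissible $f$, with coefficient field $L$ over $W[1/\ell]$. Its twist
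by $\psi^{-1}$ defines an automorphic representation $\pi$ of
$\operatorname{PGL}_2$, unramified outside $p$. It occurs in the differentials
of $Y$, with Hecke eigenvalues $\lambda_n$. The corresponding representation
of $G$ is induced from the character $\psi$ of a Borel subgroup. Since $C$
acts simply transitively on $\mathbf P^1(\F_p)$, \emph{each character of $C$
occurs in it exactly once}.

Moreover $\pi$ has no complex multiplication. The field would have to be
$\Q(\sqrt{-p})$, and the local component at $p$ would force $\psi^2$ to equal
the odd quadratic character modulo $p$. But $\psi^2$ is even.

\begin{lemma}\label{lem:diff}
There are an integral differential $g$ belonging to $\pi$, a character $\chi$
of $C$ with $\chi(\zeta)\ne1$, and representatives $\mathcal R$ for
$C/\langle\zeta\rangle$, with the following properties. Put
\[
 g'=\sum_{c\in\mathcal R}\chi(c)^{-1}c^*g,\qquad a_k=a_k(g'),\qquad
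 \varpi=1-\chi(\zeta).
\]
Then $\ord a_1<\ord\varpi$. For $\ell=3$ we have
$a_3/a_1\equiv\beta\pmod\m$, with $\beta=\pm\bar\lambda_3$. For $\ell=2$ we
have $a_2/a_1\equiv\beta$ and $a_4/a_1\equiv\beta^2\pmod\m$, with
$\beta=\bar\lambda_2$.
\end{lemma}

\begin{proof}
Choose $g$ in the $\pi$-eigenspace, integral over $\OO_L$ and with nonzero
reduction. On each component of $Y$ the canonical degree is
$\frac12|G|(\frac16-\frac1p)<|G|/12$. The number of supersingular points on a
component is $|G|/12$ for $\ell=3$, and $|G|/24$ for $\ell=2$. If $\ell=2$ and
$\bar g$ vanishes at all of them, then it vanishes doubly at all of them, by
Lemma~\ref{lem:frob}(c). So in both cases $\bar g$ is nonzero at some
supersingular point. After translating $g$ by $G$, we may assume that
$a_1(g)$ is a unit.

Write $C=C'\times\langle c_0\rangle$, where $C'$ has order prime to $\ell$ and
$c_0$ has order $\ell m$, with $m$ a power of $\ell$. For some character
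$\chi'$ of $C'$, the differential $g_1=\sum_{c\in C'}\chi'(c)^{-1}c^*g$ still
has unit first coefficient. Extend $\chi'$ to $\chi$ so that
$\xi=\chi(c_0)^{-1}$ has order $\ell m$. Take
$\mathcal R=\{cc_0^i:c\in C',\ 0\le i<m\}$. Then
\[
 a_1=\sum_{i<m}\xi^i\,a_1\bigl((c_0^i)^*g_1\bigr)=\sum_{i<m}A_i(\xi-1)^i,
\]
where the $A_i$ lie in $\OO_L$ and at least one is a unit. Now
$\ord(\xi-1)=1/(m(\ell-1))$, and the ramification index of $L$ is prime to
$\ell$. The nonzero terms of the last sum therefore have distinct valuations.
Hence
\[
 \ord a_1\le\frac{m-1}{m(\ell-1)}<\frac1{\ell-1}=\ord\varpi .
\]

By \eqref{eq:tangent}, changing $\mathcal R$ does not change $a_1$ modulo
$\varpi$. It follows that $a_1(\theta^*g')\equiv\chi(\theta)a_1\pmod\varpi$.
Lemma~\ref{lem:frob}(a),(c) then gives
$a_\ell\equiv\pm\chi(\theta)\lambda_\ell a_1\pmod\varpi$. For $\ell=2$ it also
gives $a_4\equiv\lambda_2^2a_1\pmod2$. Finally $\chi(\theta)=\pm1$ if
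$\ell=3$, and $\chi(\theta)\equiv1\pmod\m$ if $\ell=2$. Divide by $a_1$.
\end{proof}

\section{The rank-one identity}\label{sec:rank}

\paragraph{Provenance.}
The global input is Kolyvagin's theorem \cite{Ko}, in the generality proved by
Nekov\'a\v r. The use of logarithms is that of Chabauty and Coleman. In
case~C a Heegner point of larger conductor is controlled by a congruence, an
idea also used by Kriz and Li \cite{KL}.

\medskip
Let $J$ be the Jacobian of $Y$. Let $A_\pi$ be its simple quotient attached to
$\pi$, and put
$\mathcal A=A_\pi(\Qb)\otimes_{\operatorname{End}A_\pi}\C_\ell$. Galois acts
on the first factor only. We map $Y$ to $J$ by subtracting a cusp on each
component, and we ignore torsion. The following is the case we need of
\cite[Theorem~3.2]{Ne}.

\begin{theorem}[Kolyvagin, Nekov\'a\v r]\label{thm:KN}
Suppose that $\pi$ has no complex multiplication. Let $x\in Y(\Qb)$ be a point
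with complex multiplication by an order of $K$, and let $\alpha$ be a
character of $G_K$ of finite order. If the image of $x$ under some
homomorphism $J\to A_\pi$ has nonzero $\alpha$-component in $\mathcal A$, then
the $\alpha$-eigenspace of $\mathcal A$ has dimension one.
\end{theorem}

In cases A and B put $D=[Q]$ and $h=\iota^*g'$.

In case C we use the four subgroups $U\subset E_1[3]\simeq\bar E[3]$ of order
three. The group $G_K$ permutes them transitively through a cyclic group of
order four, whose quadratic character is $\eta$. We can therefore choose signs
with $\eta(\sigma U)=\eta(\sigma)\eta(U)$ for $\sigma\in G_K$. Dividing by $U$
defines a map $\iota_U:\operatorname{Spf}W[[\tau]]\to Y$. Assume that
$\lambda_3$ is a unit, and put
\[
 D=\lambda_3^{-1}\sum_U\eta(U)[\iota_U(\tau_Q)],\qquad
 h=\lambda_3^{-1}\sum_U\eta(U)\,\iota_U^*g'.
\]
Since $\sum_U\iota_U^*g'=\iota^*T_3g'=\lambda_3\iota^*g'$, we have
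\begin{equation}\label{eq:hcong}
 h\equiv\iota^*g'\pmod2 .
\end{equation}
Also $\sigma D=\eta(\sigma)\rho_Q(\sigma)^{-1}D$ for $\sigma\in G_K$. Apply
this to an element of $I\cap G_K$ with $\rho_Q(\sigma)=\zeta$. The maps
$\iota_U$ are defined over $W$, so we obtain
\begin{equation}\label{eq:zetaD}
 \zeta D=\lambda_3^{-1}\sum_U\eta(U)[\iota_U(\zeta\tau_Q)].
\end{equation}

In all three cases define, on the open unit disc,
\[
 \Lambda(\tau)=\sum_{i=0}^{\ell-1}\chi(\zeta)^{-i}
               \sum_{k\ge1}\frac{a_k}{k}(\zeta^i\tau)^k .
\]
Define $\Lambda^\flat$ by the same formula, with the coefficients of $h$ in
place of the $a_k$. In cases A and B, $\Lambda^\flat=\Lambda$.

\begin{proposition}\label{prop:identity}
Let $\sigma\in I\smallsetminus G_K$. If $\Lambda^\flat(\tau_Q)$ and
$\Lambda^\flat(\sigma\tau_Q)$ are not both zero, then
\begin{equation}\label{eq:identity}
 \Lambda(\tau_P)\,\Lambda^\flat(\sigma\tau_Q)
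 =\Lambda(\sigma\tau_P)\,\Lambda^\flat(\tau_Q).
\end{equation}
\end{proposition}

\begin{proof}
Put
\[
 z_P=\sum_{c\in C}\chi(c)^{-1}c[P],\qquad z_Q=\sum_{c\in C}\chi(c)^{-1}cD .
\]
Because $\chi(\zeta)\ne1$, these are combinations of divisors of degree zero,
each supported in one residue disc. In case C this uses \eqref{eq:zetaD}. They
define elements of $J(\Qb)\otimes\C_\ell$. By Lemma~\ref{lem:position}, $C$
acts on both through $\chi$, and $G_K$ acts on both through
$\alpha=(\chi\circ\rho_P)^{-1}$.

Let $\log_g$ be the $\ell$-adic logarithm of $J$ attached to $g$. It factors
through the $\pi$-component. On a divisor of degree zero within a residue
disc, it is computed by termwise integration. Hence
\[
 \log_gz_P=\Lambda(\tau_P),\quad \log_g\sigma z_P=\Lambda(\sigma\tau_P),\quad
 \log_gz_Q=\Lambda^\flat(\tau_Q),\quad
 \log_g\sigma z_Q=\Lambda^\flat(\sigma\tau_Q).
\]
By hypothesis, the $\pi$-component of $z_Q$ is nonzero. Since $z_Q$ is
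supported on CM points, the hypothesis of Theorem~\ref{thm:KN} holds.

The $\pi$-component of $J(\Qb)\otimes\C_\ell$ is the tensor product of
$\mathcal A$ with a representation of $G$ in which $\chi$ occurs once. Its
$(\chi,\alpha)$-eigenspace is therefore a line. So the $\pi$-component of
$z_P$ is a multiple of that of $z_Q$. Now apply the two functionals $\log_g$
and $\log_g\circ\,\sigma$.
\end{proof}

\section{The sector $\ell=3$}\label{sec:three}

\paragraph{Provenance.}
The calculation in this section is new. It proves Proposition~\ref{prop:main}
in case~A.

\subsection{The leading term}

Choose $f$ by Lemma~\ref{lem:newform}, so that $\beta\notin\F_3$. Let
$r=\sqrt{-3}$, and put
\[
 \nu=\tau+\zeta\tau+\zeta^2\tau=\frac{\tau(\tau^2-9)}{\tau^2-1},\qquad
 R(\tau)=\frac{(\tau-r)(\tau+r)^2}{\tau^2-1}.
\]
Then $j=64(\nu^2+27)$, and the involutions of $\Gamma$ change the sign of
$\nu$. We have $(\tau\mp r)^3=(\tau^2-1)(\nu\mp3r)$, whence
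\[
 R^3=(\nu-3r)(\nu+3r)^2 .
\]
The functions $R(\tau)$ and $R(-\tau)$ are eigenfunctions of $\zeta$ for the
two primitive cube roots of unity. Choose the sign of $r$ so that
$R(\zeta\tau)=\chi(\zeta)R(\tau)$. Then
\[
 \sum_i\chi(\zeta)^{-i}(\zeta^i\tau)^k=R\,H_k(\nu)
\]
for polynomials $H_k$. Indeed, the identity $3\tau=\nu+R(\tau)-R(-\tau)$ and
its square give the initial values below, and
$\tau^3=\nu\tau^2+9\tau-\nu$ gives the recurrence:
\begin{equation}\label{eq:rec3}
 H_0=0,\quad H_1=1,\quad H_2=\nu-r,\qquad
 H_{k+3}=\nu H_{k+2}+9H_{k+1}-\nu H_k .
\end{equation}

Substitute $\nu=rX$. By Appendix~\ref{app:rec}, the polynomials $H_k/k$ in $X$
are integral and tend to zero. Modulo $r$ they vanish, except for $H_1=1$ and
$H_3/3\equiv X-X^2$. Since $\ord a_1<\ord r$, Lemma~\ref{lem:diff} gives
\begin{equation}\label{eq:lead3}
 \Lambda=a_1R\,H(X),\qquad H(X)\equiv1+\beta(X-X^2)\pmod\m ,
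\end{equation}
where $H$ is a power series over $\OO$ converging on the closed unit disc. Its
values at $0,1,-1$ reduce to $1,1,1+\beta$. So $H$ takes unit values on
$\Z_3$.

\subsection{The three residue classes}

From $j(E_1)=-12288000$ we get $\nu(\tau_Q)=rm$ with $m=\pm253$. By
Lemma~\ref{lem:frob}(b), the quotient $\nu(\tau_P)/\nu(\tau_Q)$ is Galois
invariant. Therefore $\nu(\tau_P)=rn$ with $n\in\Z_3$. As $E$ has no complex
multiplication, $n\ne\pm3$ and $n\ne\pm m$.

By \eqref{eq:lead3} we have $\Lambda(\tau_Q)\ne0$, so \eqref{eq:identity}
holds. The element $\sigma$ changes the sign of $\nu$ at both points. Cube
\eqref{eq:identity} and put $\Phi(X)=H(X)/H(-X)$. We obtain
\begin{equation}\label{eq:three}
 \frac{n+3}{n-3}\,\Phi(n)^3=\frac{m+3}{m-3}\,\Phi(m)^3 .
\end{equation}
The right side reduces to $(1+\beta)^{\pm3}$, which is not in $\F_3$.

If $3\mid n$, then $\Phi(n)\equiv1$. The left side is then an element of
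$\Q_3$ times a unit congruent to $1$, which is impossible.

If $n\equiv-m\pmod3$, then \eqref{eq:three} reduces to $(1+\beta)^6=1$. This
again puts $\beta$ in $\F_3$.

Finally suppose that $\delta=n-m\in3\Z_3$; we know that $\delta\ne0$. Then
\[
 \frac{(n+3)(m-3)}{(n-3)(m+3)}=1-\frac{6\delta}{(n-3)(m+3)}
 \in1+3\delta(1+\m).
\]
By \eqref{eq:lead3},
\[
 \frac{\Phi'}{\Phi}(m)=\frac{H'}{H}(m)+\frac{H'}{H}(-m)\equiv-\beta ,
\]
so $\Phi(n)^3/\Phi(m)^3\in1+3\delta(-\beta+\m)$. Equation \eqref{eq:three}
now forces $\beta=1$. This contradiction closes case A.

\section{The sector $\ell=2$}\label{sec:two}

\paragraph{Provenance.}
The calculation in this section is new. It proves Proposition~\ref{prop:main}
in cases~B and~C.

\subsection{The leading term}

For now let $f$ be any admissible form for which $\lambda_3$ is a unit. Let
$\omega$ be a primitive cube root of unity. For $b^3=1$ put
\[
 u=\sum_{s\in\Gamma}s\tau=\frac{\tau(\tau^3+8)}{\tau^3-1},\qquad
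 R_b=2(\tau+i_b\tau)-u .
\]
Then $j=27u^3$. The function $R_b$ is fixed by $i_b$ and changes sign under
the other two involutions. With $t=\tau+i_1\tau$ and $t'=u-t$, the orbit of
$\tau$ is the set of roots of
\[
 X^4-uX^3+8X+u=(X^2-tX+t+2)(X^2-t'X+t'+2).
\]
Thus $tt'=-u-4$. The substitution $\tau\mapsto\tau/b$ transfers formulas from
$i_1$ to $i_b$, and gives $R_b^2=u^2+4bu+16b^2$.

Write the $R_b$-eigencomponent of $4\tau^k$ as $R_bH_{k,b}(u)$. Power sums of
the two quadratic factors give
\begin{equation}\label{eq:rec2}
\begin{gathered}
 H_{0,b}=0,\quad H_{1,b}=1,\quad H_{2,b}=u-2b,\quad H_{3,b}=u^2-2bu-2b^2,\\
 H_{k+4,b}=uH_{k+3,b}-8H_{k+1,b}-uH_{k,b}.
\end{gathered}
\end{equation}
Substitute $u=2v$. By Appendix~\ref{app:rec}, the polynomials $H_{k,b}/k$ in
$v$ are integral and tend to zero. Modulo $2$ they vanish, except for
$k=1,2,4$, where they are $1$, $v+b$ and $b^2v$. Since $\ord a_1<1$,
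Lemma~\ref{lem:diff} gives
\begin{equation}\label{eq:lead2}
 \Lambda=\frac{a_1}2\bigl(R_\omega H_\omega(v)+R_{\omega^2}H_{\omega^2}(v)\bigr),
 \qquad H_b(v)\equiv1+\beta(v+b)+\beta^2b^2v\pmod\m .
\end{equation}
By \eqref{eq:hcong}, the same formula holds for $\Lambda^\flat$, with series
$H_b^\flat\equiv H_b$. Putting $\gamma=\beta+\beta^2$, we have
\begin{equation}\label{eq:values}
 H_b(0)\equiv1+b\beta,\qquad H_b(1)\equiv1+b^2\gamma\qquad(b=\omega,\omega^2).
\end{equation}

By Lemma~\ref{lem:frob}(b), $u$ takes values in $\Q_2$ at $P$ and at $Q$. From
now on $v\in\Z_2$ denotes $u(\tau_P)/2$, so that $j(E)=216v^3$. The value of
$u/2$ at $Q$ is $11$. As $E$ has no complex multiplication, $v\ne2$ and
$v\ne11$. Put
\[
 X_b=R_b(\tau_P)H_b(v),\qquad Y_b=R_b(\tau_Q)H_b^\flat(11).
\]
By \eqref{eq:values}, $Y_\omega$ and $Y_{\omega^2}$ are not both zero. At each
of the two points, $\sigma$ changes the sign of exactly one of $R_\omega$ and
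$R_{\omega^2}$. So Proposition~\ref{prop:identity} applies, and
\eqref{eq:identity} becomes
\begin{align}
 X_\omega Y_{\omega^2}&=X_{\omega^2}Y_\omega
   &&\text{if }\rho_P(\sigma)=\rho_Q(\sigma),\label{eq:same}\\
 X_\omega Y_\omega&=X_{\omega^2}Y_{\omega^2}
   &&\text{if }\rho_P(\sigma)=\zeta\rho_Q(\sigma).\label{eq:opp}
\end{align}
We shall deduce that $\beta$ is a root of a monic cubic over $\F_2$ which
depends only on $P$ and $Q$, and not on $f$. This will contradict
Lemma~\ref{lem:newform}.

\subsection{Even $v$}

At $P$ we have
\[
 R_\omega^2=4(v-2)(v-2\omega^2),\qquad R_{\omega^2}^2=4(v-2)(v-2\omega).
\]
For even $v$ the quotient $R_\omega/R_{\omega^2}$ therefore reduces to some
$\kappa\in\{\omega,\omega^2\}$. At $Q$ the same quotient reduces to $1$. By
\eqref{eq:values}, equations \eqref{eq:same} and \eqref{eq:opp} reduce to
\begin{align*}
 \kappa(1+\omega\beta)(1+\omega\gamma)&=(1+\omega^2\beta)(1+\omega^2\gamma),\\
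 \kappa(1+\omega\beta)(1+\omega^2\gamma)&=(1+\omega^2\beta)(1+\omega\gamma),
\end{align*}
respectively. For $\kappa=\omega$ these say $\beta^3+\beta^2+1=0$ and
$\beta^3+\beta+1=0$. For $\kappa=\omega^2$ each implies $(\beta+1)^3=0$.

Thus $v$ is odd, that is, $\ord_2j(E)=3$. This is the assertion in case C.

\subsection{Odd $v$ in case B}

Here $H_b^\flat=H_b$. Equation \eqref{eq:opp} reduces to
$(1+\omega^2\gamma)^2=(1+\omega\gamma)^2$. This gives $\gamma=0$, and hence
$\beta^3+\beta=0$.

It remains to treat \eqref{eq:same}. In this situation $\rho_P=\rho_Q$, by
Lemma~\ref{lem:position}. Put $\kappa_b=R_b(\tau_P)/R_b(\tau_Q)$.
Lemma~\ref{lem:frob}(b) shows that $\kappa_1\in\Q_2$, and that $\kappa_\omega$
and $\kappa_{\omega^2}$ are conjugate elements of $\Q_2(\omega)$.

Since $\kappa_1^2=((v+1)^2+3)/147$, we must have $v\equiv3\pmod4$. So
$\delta=v-11$ is a nonzero element of $4\Z_2$. It follows that
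$\kappa_\omega^2\equiv1\pmod8$. Hence $\kappa_\omega$ and its conjugate are
both congruent to $1$, or both to $-1$, modulo $4$. Their quotient $\kappa$
therefore satisfies $\kappa\equiv1\pmod4$. On the other hand,
\[
 \kappa^2=\frac{(v-2\omega^2)(11-2\omega)}{(v-2\omega)(11-2\omega^2)}
 \in1+2\delta(1+\m).
\]
Consequently $\kappa\in1+\delta(1+\m)$.

Equation \eqref{eq:same} reads
$\kappa H_\omega(v)H_{\omega^2}(11)=H_{\omega^2}(v)H_\omega(11)$. Subtract,
divide by $\delta$, and reduce. At the argument $1$ we obtain
\[
 H_\omega H_{\omega^2}
 +\bigl(H_\omega'H_{\omega^2}-H_{\omega^2}'H_\omega\bigr)\equiv0 .
\]
By \eqref{eq:lead2}, the first term is $1+\beta+\beta^4$ and the bracket is
$\beta^3$. So $(1+\beta)(1+\beta^3)=0$, which gives $\beta^3+1=0$. This closes
case B and proves Proposition~\ref{prop:main}.

\section{Proof of the main theorems}\label{sec:main}

We use the following theorem of Bilu, Parent and Rebolledo \cite{BPR}: if
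$p\ge17$ and the mod $p$ image of $E/\Q$ normalizes a split Cartan subgroup,
then $E$ has complex multiplication.

\begin{proof}[Proof of Theorem~\ref{thm:FM}]
Let $K$ be the CM field of $E'$. The curve $E$ has complex multiplication, by
\cite{BPR} if $p$ splits in $K$, and by Proposition~\ref{prop:main} if $p$ is
inert. The projective image is dihedral of order $2(p\pm1)$, and so has only
one abelian subgroup of index two. Hence the CM field of $E$ is $K$.

After an isogeny of degree at most three, $E$ is a twist of $E'$. Its Hecke
character is then $\mu\epsilon$, where $\mu$ is that of $E'$ and $\epsilon$
takes values in $\OO_K^\times$. Modulo $p$, the character $\mu\epsilon$ equals
$\mu$ or its conjugate. The quotient of those two has order $p\pm1>6$, so the
second alternative is impossible. Hence $\epsilon=1$. The Tate modules of $E$
and $E'$ are induced from the same character, so the curves are isogenous.
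\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:serre}]
Let $\ell\in\{2,3\}$ be the prime in the statement, and suppose that the
representation is not surjective. By \cite{Ma,Se81,BPR}, its image normalizes
a nonsplit Cartan subgroup. Complex conjugation lies outside that subgroup.
Thus $E[p]\otimes\F_{p^2}$ is induced from a character $\mu$ of an imaginary
quadratic field $K$.

We first follow Serre's local analysis \cite{Se72}. At a multiplicative prime
other than $p$, inertia is unipotent and hence trivial. At $p$, ordinary or
multiplicative reduction would give a projective element of order $p-1$, which
the normalizer does not contain. So the reduction at $p$ is supersingular.
Therefore $p$ is inert in $K$, and $\mu$ is a fundamental character of level
two on inertia there. In particular, $K$ is ramified only at $\ell$.

Let $\mathfrak l$ be the prime of $K$ above $\ell$, and let $c$ be the
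conductor exponent of $\mu$ at $\mathfrak l$. The conductor formula for induced
representations gives
\[
 \ord_\ell(\operatorname{disc}K)+c\le k .
\]
The determinant is cyclotomic, so on $\Z_\ell^\times$ the character $\mu$
equals the quadratic character of $K$. If $K=\Q(\sqrt{-2})$, then $\mu$ is
nontrivial on $1+4\Z_2\subset1+\mathfrak l^4$. This gives $c\ge5$ and $k\ge8$,
contrary to hypothesis. So either $K=\Q(\sqrt{-3})$ and $c\le3$, or $K=\Q(i)$
and $c\le5$.

Let $\mu_0$ be the corresponding character for $E_{27}$ or $E_{32}$. After
conjugating $\mu$ if necessary, $\mu/\mu_0$ is unramified outside
$\mathfrak l$ and trivial on $\Z_\ell^\times$. As $K$ has class number one,
$\mu/\mu_0$ is a character of
\[
 (\OO_K/\mathfrak l^3)^\times/\OO_K^\times(\Z/9)^\times
 \qquad\text{or}\qquad
 (\OO_K/\mathfrak l^5)^\times/\OO_K^\times(\Z/8)^\times .
\]
The first group is trivial. The second has order two, and its nontrivial
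character is that of $K(\sqrt2)/K$. Hence $E$ is congruent to a quadratic twist
of $E_{27}$ or $E_{32}$. This contradicts Proposition~\ref{prop:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fermat}]
The Frey curve has $j=1728b^3/c^p$. If it had complex multiplication, then $j$
would be integral and $c=\pm1$. By Euler's determination of the integral
points on $y^2=x^3\pm1$, we would have $(a,b)=(\pm3,-2)$ and $j=-13824$. This
is not a CM value.

Theorem~\ref{thm:FM} now excludes $E_{27}$ for $p\ge17$. The curve $E_{288}$
is excluded by \cite{BPR} when $p\equiv1\pmod4$. When $p\equiv3\pmod4$,
Proposition~\ref{prop:main} would give $\ord_2j=3$. But $\ord_2j\ge6$ if $c$ is
odd, and $\ord_2j<0$ if $c$ is even.

Finally we use \cite[\S\S2--3, Tables 1 and 2]{FNS}. It is shown there that
$b\not\equiv4\pmod8$, that $8\mid b$ forces a congruence with a twist of
$E_{27}$, and that $9\mid a$ forces a congruence with a twist of $E_{288}$.
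\end{proof}

\section{Concluding perspective}\label{sec:end}

The argument is uniform in $p$ because the residue disc does not depend on
$p$. The level enters only through the choice of one newform. All finite
calculations particular to the proof are displayed above or in the two
appendices, and none needs a computer.

The method uses the fact that one Taylor coefficient governs the leading part
of both logarithms. For conductor exponents $3^5$ and $2^8$, and for general
additive reduction, we have not obtained such a formula. For $x^2+y^3=z^p$
with $p>37$, the classes which remain are those of the five curves 54a1, 96a1,
864a1, 864b1 and 864c1. They have no complex multiplication, so Heegner points
do not apply to their twists of $X(p)$ in the same way. The Catalan solution
belongs to 864b1.

\appendix

\section{The two recurrences}\label{app:rec}

The order of a polynomial means the least order of its coefficients.

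For \eqref{eq:rec3}, with $\nu=rX$, induction gives
\[
 2\ord H_{3q+s}\ge q+s-1\qquad(q\ge0,\ s=1,2,3).
\]
Hence $H_k/k\to0$, and $r$ divides $H_k/k$ unless $k\in\{1,3,9\}$. We have
$H_3=\nu^2-r\nu+9=3(X-X^2+3)$. Modulo $r^5$ the recurrence gives
\begin{align*}
 H_4&\equiv\nu^3-r\nu^2-\nu, & H_5&\equiv\nu^4-r\nu^3-2\nu^2+r\nu, &
 H_6&\equiv2r\nu^2,\\
 H_7&\equiv\nu^2-\nu^4, & H_8&\equiv-r\nu^2, & H_9&\equiv0 .
\end{align*}
So $r$ also divides $H_9/9$.

For \eqref{eq:rec2}, with $u=2v$, induction gives
\[
 \ord H_{4q+s,b}\ge q,\ q+1,\ q+1,\ q+2\qquad\text{for }s=1,2,3,4 .
\]
Hence $H_{k,b}/k\to0$, and $2$ divides $H_{k,b}/k$ unless $k\in\{1,2,4,8\}$.
We have $H_{4,b}=8v^3-8bv^2-4b^2v-8$. Modulo $16$ the recurrence gives
\[
 H_{5,b}\equiv8b^2v^2-2v,\quad H_{6,b}\equiv8v^2+4bv,\quad
 H_{7,b}\equiv8v^3+4b^2v,\quad H_{8,b}\equiv0 .
\]
So $2$ also divides $H_{8,b}/8$.

\section{The trace calculation at $2$}\label{app:trace}

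Let $p\equiv3\pmod4$ with $p>37$, and write $B=\sum_{j\le3}b_jX^j$ with
$b_3=1$. We have $\lambda_3\lambda_2^j\equiv\lambda_{3\cdot2^j}\pmod2$. For
even $\psi\ne1$, formula \eqref{eq:trace} therefore gives
\[
 \sum_f\lambda_3B(\lambda_2)\equiv\sum_{y\in\F_p^\times/\pm1}w(y)\psi(y)
 \pmod\m ,
\]
where $w$ is a function with values in $\F_2$ which does not depend on $\psi$.
The group $\F_p^\times/\pm1$ has odd order. By Fourier inversion, it is enough
to show that $w$ is not constant.

Label $y\in\F_p^\times$ by $Z=24(y+y^{-1}+2)$. Replacing $y$ by $-y$ replaces
$Z$ by $96-Z$. In \eqref{eq:trace}, a divisor $d$ contributes weight $d$ at the
points with label $24(d+n/d)^2/n$. A pair $\pm t$ contributes weight
$\mathbf H(4n-t^2)$ at the points with label $24t^2/n$, if there are any. The
term $t=0$ has weight $\mathbf H(4n)$, which is even. Among the values of
$4n-t^2$ that occur, $\mathbf H$ is a $2$-adic unit exactly for
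$3,8,11,23,32,47,71$. The labels of odd weight are thus the following, with
$4n-t^2$ in parentheses.
\[
\begin{array}{c|l|l}
 n&\text{divisor terms}&\text{elliptic terms}\\ \hline
 24&625,\ 121&25\ (71),\quad49\ (47),\quad64\ (32)\\
 12&338,\ 98&2\ (47),\quad32\ (32),\quad50\ (23)\\
 6&196&4\ (23),\quad64\ (8)\\
 3&128&8\ (11),\quad32\ (8),\quad72\ (3)
\end{array}
\]
There are fifteen distinct labels. The first row always occurs in $w$, because
$b_3=1$.

The label $625$ belongs to $y=24$. We have $w(24)=1$ unless $p$ divides one of
the numbers $625-Z$ with $Z\ne625$, or one of the numbers $529+Z$. These are
\begin{gather*}
 623,621,617,600,593,576,575,561,553,527,504,497,429,287,\\
 531,533,537,554,561,578,579,593,601,627,650,657,725,867,1154 .
\end{gather*}
Their only prime factors in our range are $59,71,79,179$. The label $121$
belongs to $y=8/3$. None of $59,79,179$ divides $121-Z$ with $Z\ne121$, or
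$25+Z$. So $w(8/3)=1$ for those three primes.

Next, $w(1)=0$ unless $p$ divides some $Z(96-Z)$. In our range this happens
only for $p=47$ and $p=71$. So $w$ is nonconstant for all other $p$.

For $p=71$ the label $25$ gives $w(1)=1$. The support of $w$ has at most
$1+2\cdot14=29$ elements, in a group of order $35$.

For $p=47$ we have $w(24)=1$. The labels $32,64,72$ are absent, because $-2$
and $-3$ are not squares, and the labels $2,49$ belong to the class of $1$. The
support has at most $1+2\cdot10=21$ elements, in a group of order $23$.

In every case $w$ is nonconstant, as required.

\begin{thebibliography}{99}\small
\bibitem{BPR} Y. Bilu, P. Parent and M. Rebolledo, \emph{Rational points on
$X_0^+(p^r)$}, Ann. Inst. Fourier 63 (2013), 957--984.
\bibitem{Chi} F. Chiba, \emph{The generalized Fermat equation $x^4+y^5=z^p$},
arXiv:2612.45399.
\bibitem{Ch} P. Chocian, \emph{The primitive generalized Fermat equation
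$x^3+y^5=z^7$: a computer-assisted proof}, arXiv:2609.26996.
\bibitem{DM} H. Darmon and L. Merel, \emph{Winding quotients and some variants
of Fermat's Last Theorem}, J. Reine Angew. Math. 490 (1997), 81--100.
\bibitem{DL} N. Dogra and S. Le Fourn, \emph{Quadratic Chabauty for modular
curves and modular forms of rank one}, Math. Ann. 380 (2021), 393--448.
\bibitem{FNS} N. Freitas, B. Naskr\k{e}cki and M. Stoll, \emph{The generalized
Fermat equation with exponents $2,3,n$}, Compos. Math. 156 (2020), 77--113;
arXiv:1703.05058.
\bibitem{Ja} M. Jaswal, \emph{The rational points of the non-split Cartan
modular curve of level $121$}, arXiv:2611.25183.
\bibitem{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves},
Ann. of Math. Studies 108, Princeton, 1985.
\bibitem{Ko} V. Kolyvagin, \emph{Euler systems}, The Grothendieck Festschrift
II, Birkh\"auser, 1990, 435--483.
\bibitem{KL} D. Kriz and C. Li, \emph{Goldfeld's conjecture and congruences
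between Heegner points}, Forum Math. Sigma 7 (2019), e15.
\bibitem{Le} P. Lemos, \emph{Serre's uniformity conjecture for elliptic curves
with rational cyclic isogenies}, Trans. Amer. Math. Soc. 371 (2019), 137--146.
\bibitem{Ma} B. Mazur, \emph{Rational isogenies of prime degree}, Invent. Math.
44 (1978), 129--162.
\bibitem{Ne} J. Nekov\'a\v r, \emph{The Euler system method for CM points on
Shimura curves}, in $L$-functions and Galois representations, London Math.
Soc. Lecture Note Ser. 320, 2007, 471--547.
\bibitem{SV} R. Schoof and M. van der Vlugt, \emph{Hecke operators and the
weight distributions of certain codes}, J. Combin. Theory Ser. A 57 (1991),
163--186.
\bibitem{Se72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points
d'ordre fini des courbes elliptiques}, Invent. Math. 15 (1972), 259--331.
\bibitem{Se81} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de
densit\'e de Chebotarev}, Publ. Math. IH\'ES 54 (1981), 123--201.
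\bibitem{St1} E. Studnia, \emph{$L$-functions and rational points for Galois
twists of modular curves}, arXiv:2501.01315.
\bibitem{St2} E. Studnia, \emph{Congruences modulo $23$ to $y^2=x^3-23$ are
trivial}, arXiv:2507.20801.
\bibitem{Tu} G. C. Turcas, \emph{On Serre's uniformity question and the
Bombieri--Lang conjecture}, arXiv:2612.13015.
\end{thebibliography}

\end{document}
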